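\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\BB}{\mathfrak B}
\newcommand{\ep}{\varepsilon}
\newcommand{\jr}{\langle r\rangle}

\begin{document}

\title[Blow-up for the Hall MHD]{Finite-time blow-up for the viscous and resistive Hall magnetohydrodynamic equations in a convex polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
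We prove that the incompressible Hall magnetohydrodynamic equations, with full viscosity and resistivity and without external force, can develop a singularity from smooth initial data. The solutions depend on two space variables and are defined in a convex polygon with perfectly conducting walls. Every regular polygon with sufficiently many sides is allowed. The magnetic field stays bounded but loses continuity at a vertex, and the current density grows at least like $(T-t)^{-1/2}$. The same holds for the resistive electron MHD. The singularity is asymptotic to a backward self-similar solution in a wedge, which we construct by a degree argument in the limit of a strong magnetic field.
\end{abstract}

\maketitle

\section{Introduction}

We consider the incompressible Hall magnetohydrodynamic equations (Hall MHD)
\begin{subequations}\label{HMHD}
\begin{align}
&\partial_tu-\nu\Delta u+u\cdot\nabla u+\nabla p=J\times B,\qquad J=\curl B,\\
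&\partial_tB+\curl E=0,\qquad E=\eta J+hJ\times B-u\times B,\label{HMHDb}\\
&\dv u=\dv B=0,
\end{align}
\end{subequations}
for the velocity $u$, the pressure $p$ and the magnetic field $B$. The viscosity $\nu$, the resistivity $\eta$ and the Hall constant $h$ are positive. Equation \eqref{HMHDb} with $u=0$ is the electron MHD. When the three components of $u$ and $B$ depend only on $(x_1,x_2)$, the systems are called $2\frac12$D.

Global weak solutions of \eqref{HMHD} were constructed in \cite{ADFL}. Local smooth solutions and blow-up criteria are in \cite{CDL,CL}, and eventual regularity is studied in \cite{JS}. The $2\frac12$D system is globally regular when $h=0$. For $h>0$ it is supercritical, and whether large smooth solutions stay smooth is a well-known question \cite{CWolf,RY}. Chae and Wolf \cite{CWolf} proved partial regularity. Bae, Kang and Shin \cite{BKS} showed that the velocity obeys better bounds than the magnetic field, and deduced global existence in $\R^2$ when the third component of the initial current is small.

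The singularities of which we are aware require the removal of resistivity or the addition of a force. Chae and Weng \cite{CWeng} treated $\eta=0$, where the equations are also ill-posed in general \cite{JO}, and Dai \cite{Dai} treated a forced electron MHD. The recent forced singularities of the 3D Navier--Stokes equations (see \cite{LR}) solve a forced version of \eqref{HMHD} with $B=0$, and do not involve the Hall term. Some classes of self-similar singularities of the electron MHD were excluded in \cite{DGW}.

This paper has two aims: (i) to prove blow-up for the unforced, viscous and resistive $2\frac12$D system in a bounded domain; (ii) to construct the self-similar solution which produces the singularity.

\subsection{Blow-up of the $2\frac12$D Hall MHD}
Let $\Omega\subset\R^2$ be a bounded convex polygon. We impose the no-slip and perfect conductor conditions
\begin{equation}\label{BC}
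u=0,\qquad E\times n=0\qquad\text{on }\partial\Omega .
\end{equation}
For the second, nonlinear, condition see \cite{ADFL,Soe}. It freezes $B\cdot n$ at its initial value, and it lets no energy cross the wall. By a \emph{strong solution} on $[0,T)$ we mean a weak solution with
\[
u\in C([0,T);L^4)\cap L^2_{\rm loc}([0,T);H^1_0),\quad B\in C(\overline\Omega\times[0,T)),\quad \nabla B\in L^q_{\rm loc}([0,T);L^p),\quad \tfrac2p+\tfrac2q<1 .
\]
The $L^2$ estimate for a difference shows that strong solutions are unique. They satisfy
\[
\frac12\frac{d}{dt}\left(\|u\|_{L^2}^2+\|B\|_{L^2}^2\right)+\nu\|\nabla u\|_{L^2}^2+\eta\|J\|_{L^2}^2=0 .
\]
For $\kappa>0$ let $K=K_\kappa=\{x_2>\kappa|x_1|\}$.

\begin{theorem}\label{T1}
There is $\kappa_0>0$ with the following property. Let $\nu,\eta,h>0$ and $0<\kappa<\kappa_0$. Let $\Omega$ be a bounded convex polygon which is symmetric in $x_1$ and coincides with $K_\kappa$ near $0$. Then there are $T<\infty$ and a divergence-free $B_0\in C^\infty(\overline\Omega)$ such that \eqref{HMHD}--\eqref{BC} has a strong solution on $[0,T)$ with initial data $(0,B_0)$, and
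\[
\sup_{t<T}\left(\|u(t)\|_{L^4}+\|B(t)\|_{L^\infty}\right)<\infty,\qquad B\big(\sqrt{T-t}\,y,t\big)\to\BB(y)\quad\text{as }t\nearrow T,
\]
locally uniformly on $\overline K$, where $\curl\BB\not\equiv0$. In particular, $B$ has no continuous extension to $(x,t)=(0,T)$, and
\[
\liminf_{t\nearrow T}\sqrt{T-t}\,\|J(t)\|_{L^\infty}>0 .
\]
The same is true for the electron MHD.
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item The theorem applies to every regular polygon with sufficiently many sides. It also gives singular solutions of the 3D equations in $\Omega\times\mathbb T$.
\item The singularity is due to the Hall term. If $h=0$, the two bounds in the theorem make $B$ H\"older continuous up to time $T$, by Lemma \ref{Lmax}.
\item We do not settle the Cauchy problem in $\R^2$ or $\R^3$, nor the cases of a smooth wall or of $B\cdot n=0$. The proof uses a corner, however flat, through whose sides magnetic flux passes. The two frozen normal components then fix $(B_1,B_2)$ at the vertex.
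\end{enumerate}
\end{remark}

\subsection{Self-similar solutions of the electron MHD}
By a change of units we take $\eta=h=1$. We look for solutions of the electron MHD in $K$ of the form
\begin{equation}\label{ansatz}
B(x,t)=\BB\Big(\frac{x}{\sqrt{-t}}\Big),\qquad \BB=A(e_1+U),\qquad U=(\nabla^\perp\phi,\beta),
\end{equation}
where $A>0$, $\phi$ is even in $y_1$ and vanishes on $\partial K$, and $\beta$ is odd in $y_1$.

\begin{theorem}\label{T2}
For $0<\kappa<\kappa_0$ and $A\ge A_0(\kappa)$, the electron MHD in $K_\kappa$ with $E\times n=0$ has a solution \eqref{ansatz} with $\curl\BB\not\equiv0$. The profile is bounded, belongs to $W^{1,p}_{\rm loc}(\overline K)$ for some $p>2$, is smooth on $\overline K\setminus\{0\}$, and converges uniformly along rays at infinity.
\end{theorem}

We describe the idea. For large $A$ the field is close to a magnetostatic equilibrium, and the current vanishes on the field lines which reach the wall. The closed field lines form an island. The island loses flux through Ohm's law averaged over each line, as in the diffusion theory of Grad and Hogan \cite{GH}. However, its field must remain comparable to the surrounding field, which is fixed by the walls. So the island does not fade, and instead shrinks to a point in finite time.

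As $A\to\infty$ and then $\kappa\to0$, the profile equation becomes a free boundary problem in the half-plane, which is homotopic to the problem for the Lamb--Chaplygin dipole. In Section \ref{S3} we find a compact and isolated set of its solutions. In Section \ref{S4} we return to finite $A$ by a degree argument. The main point there is an estimate at infinity which is uniform in $A$. It comes from differentiating along a modified dilation which maps field lines to field lines. In Section \ref{S5} we truncate the profile and add the velocity.

\section{Preliminaries}

We write $a\lesssim b$ for $a\le Cb$. We put $r=|y|$, $\jr=(1+r^2)^{1/2}$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\{f,g\}=\nabla^\perp f\cdot\nabla g$. Discs are denoted by $D_\rho(y)$ and $D_\rho=D_\rho(0)$, and $\HH=\{y_2>0\}$. The Dirichlet Green operator of $-\Delta$ in a domain $D$ is $G_D$.

\subsection{Linear estimates}
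A field $V=(\nabla^\perp\phi,b)$ on $D=\Omega$ or $K$ is \emph{admissible} if $\phi=0$ on $\partial D$, and \emph{symmetric} if $\phi$ is even and $b$ is odd in the first variable. We have $\curl V=(-\nabla^\perp b,\Delta\phi)$, and $\|\nabla V\|_{L^2}=\|\curl V\|_{L^2}$ for admissible $V$ of bounded support \cite{Gri}. The equation $V+\curl E=0$ always means
\[
\int V\cdot\Phi+E\cdot\curl\Phi=0\qquad\text{for all }\Phi\in C_c^\infty(\overline D;\R^3).
\]
It therefore contains the condition $E\times n=0$, and its horizontal part reads $\phi=E_3$. Let $\mathcal V_p$ be the space of admissible fields in $W^{1,p}(\Omega)$.

\begin{lemma}\label{Lmax}
Given $\Omega$ and $\Lambda$, there is $p_0\in(2,4)$ such that the following holds for $2\le p\le p_0$ and $1<q<\infty$. If $c=c(x)$ is measurable and $|c|\le\Lambda$, then
\[
L_cV=V+\curl(\curl V+\curl V\times c)
\]
is an isomorphism $\mathcal V_p\to\mathcal V_{p'}^*$ and has maximal $L^q$-regularity, with bounds independent of $c$.
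\end{lemma}

\begin{proof}
The term containing $c$ is skew. So $L_c$ on $\Omega$ and $\partial_t+L_c$ on $\Omega\times\R$ are isomorphisms when $p=q=2$. For $c=0$ the operator consists of the Dirichlet Laplacian for $\phi\in L^p$ and the Neumann Laplacian for $b\in(W^{1,p'})^*$, for which the lemma is known \cite{Gri,Gro}. Hence the solution spaces with $q=p$ near $2$ form complex interpolation scales. Invertibility is an open property on such scales \cite{Sne}, and maximal regularity does not depend on $q$ \cite{Dore}.
\end{proof}

If $\alpha=1-2/p-2/q>0$, the maximal regularity space embeds in $C^{\alpha,\alpha/2}$. We also need a local form of the lemma, obtained by cutting off $\phi$ and $b$ and using Caccioppoli's inequality. If $(\nabla^\perp g,k)+\curl(\curl V+\curl V\times c+E)=0$ in $K$, then
\begin{equation}\label{Meyers}
\|V\|_{W^{1,p}(K\cap D_1(y))}\lesssim\|E\|_{L^p}+\|g\|_{L^p}+\|k\|_{L^2}+\|V\|_{L^\infty},
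\end{equation}
where the norms on the right are taken on $K\cap D_2(y)$.

\subsection{Level curves}\label{Slevel}
Let $\Psi\in H^2$ in a bounded Lipschitz domain $D$. By \cite{BKK}, almost every level set is a finite disjoint union of $C^1$ curves on which $\nabla\Psi\ne0$. Each of them is closed or is an arc with ends on $\partial D$. Statements about level curves refer to almost every level. For a closed level curve $\gamma$, let $Q_\gamma$ be its interior and
\[
T_\gamma=\int_\gamma\frac{dl}{|\nabla\Psi|},\qquad \langle F\rangle_\gamma=\frac1{T_\gamma}\int_\gamma\frac{F\,dl}{|\nabla\Psi|}.
\]
We say that $F$ has \emph{zero mean} if $\int_QG(\Psi)F=0$ for every open $Q\Subset D$ and every smooth $G$ vanishing near $\Psi(\partial Q)$. For example, $\{\Psi,\beta\}$ has zero mean if $\beta\in H^1$. The coarea formula gives two facts, in the spirit of \cite{KPR}.
\begin{enumerate}
\item If $F\in L^2$ and $\int F\{\Psi,\zeta\}=0$ for all $\zeta\in C_c^\infty(D)$, then $F$ is constant on level curves. If this holds for all $\zeta\in C^\infty(\overline D)$, then $F=0$ on the arcs. To see this, replace $\zeta$ by $G(\Psi)\zeta$.
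\item If $F$ has zero mean, then $\langle F\rangle_\gamma=0$ on closed level curves, and $F1_{\{\nabla\Psi=0\}}$ has zero mean. These are the absolutely continuous and singular parts of the image of $1_QF\,dy$ under $\Psi$.
\end{enumerate}
Recall also that $\Delta\Psi=0$ a.e.\ on $\{\nabla\Psi=0\}$, and that $\nabla\Psi=0$ a.e.\ on the preimage of a null set.

\subsection{Symmetrization and degree}
Let $v\ge0$ be Lipschitz, compactly supported, and $C^1$ on $\{v>0\}$. Brock's continuous Steiner symmetrization $v^\tau$ \cite{Brock} acts on each horizontal line. It moves every interval of a superlevel set rigidly, with velocity equal to minus its center, and merges intervals which meet. It satisfies $|v^\tau-v|\le C\tau$ and $\int|\nabla v^\tau|^2\le\int|\nabla v|^2$. By \cite[Theorem 6.2]{Brock}, if these integrals differ by $o(\tau)$, then $v$ is \emph{locally symmetric} in $y_1$. This implies the following: if $0<v(y)<\sup v$, $\partial_1v(y)>0$, and $y'$ is the first point to the right of $y$ with $v(y')=v(y)$, then $\partial_1v(y')=-\partial_1v(y)$. See \cite{WZ} for an application to steady Euler flows.

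We use Smale's degree \cite{Smale}. A smooth Fredholm map of index zero, defined on an open set and having a compact zero set, has a degree modulo $2$. The degree counts the zeros when they are nondegenerate, and is invariant under homotopies with compact zero set.

\section{The limit problem in the half-plane}\label{S3}

Throughout the paper we associate with $U=(\nabla^\perp\phi,\beta)$ the functions
\begin{equation}\label{not}
\begin{gathered}
\Psi=\phi-y_2,\qquad j=-\Delta\phi,\qquad g=\tfrac12(y\cdot\nabla\Psi-\Psi),\qquad k=\tfrac12y\cdot\nabla\beta,\\
Z=\tfrac12y\cdot\nabla U=(\nabla^\perp g,k).
\end{gathered}
\end{equation}
Let $\sigma\in[0,1]$, and let $j\in L^6(\HH)$ be even in $y_1$ with bounded support. We call $\phi=G_\HH j$ a \emph{$\sigma$-equilibrium} if
\begin{equation}\label{equil}
\{\Psi,j\}=0,\qquad j-\tfrac12(1-\sigma)\Psi_++\sigma g\ \text{ has zero mean}.
\end{equation}
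It is \emph{positive} if $j\ge0$ and $j=0$ outside $W=\{\Psi>0\}$. The case of interest is $\sigma=1$.

For a $\sigma$-equilibrium, $\Psi\in C^{1,2/3}(\overline\HH)$ and the critical values form a compact null set. By Section \ref{Slevel}, $j=0$ on unbounded level curves. Also $W\cap\{\nabla\Psi=0\}$ is null, because the second function in \eqref{equil} equals $-\Psi/2$ there. On a closed curve $\gamma$ of level $s$, the divergence theorem gives
\begin{align}
j|_\gamma&=\tfrac12(1-\sigma)s_++\sigma\big(\tfrac12s\pm|Q_\gamma|/T_\gamma\big),\label{jgamma}\\
\pm\int_\gamma|\nabla\Psi|\,dl&=\int_{Q_\gamma}j=\int_{Q_\gamma}\tfrac12(1-\sigma)\Psi_++\sigma\big(\tfrac32\Psi-s\big).\label{flux}
\end{align}
The sign is $+$ if $\Psi$ increases inward. Moreover,
\begin{equation}\label{iso}
4\pi|Q_\gamma|\le|\gamma|^2\le T_\gamma\int_\gamma|\nabla\Psi|\,dl .
\end{equation}
A positive equilibrium is superharmonic, so all signs are $+$ and $j\ge\Psi_+/2$. Its pressure is $P=\int_0^\infty\sum_{\gamma\subset\{\Psi=s\}}j|_\gamma1_{Q_\gamma}\,ds$, and for smooth vector fields $\xi$
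\begin{equation}\label{press}
\int j\,\xi\cdot\nabla\Psi=-\int P\dv\xi,\qquad 0\le P\le\|j\|_{L^\infty}\Psi_+ .
\end{equation}

\subsection{Shape and compactness of positive equilibria}

\begin{lemma}\label{Lshape}
Let $\phi\not\equiv0$ be a positive $\sigma$-equilibrium and $d=\sup_Wy_2$. Then
\begin{enumerate}
\item $\partial_1\Psi\le0$ for $y_1>0$;
\item $\Psi(0,t)>0$ for $0<t<d$, and $\partial_2\Psi(0,0)\ge1$;
\item $\{\Psi<0\}=\HH\setminus\overline W$, and $\nabla\Psi\neq0$ on this set.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Call a nonzero, noncritical value of $\Psi$ regular. Near a regular level curve $j=F(\Psi)$. If $\Psi\in C^{n,\alpha}$ there, then $T_\gamma$ is a $C^{n-1,\alpha}$ function of the level. So \eqref{jgamma} and Schauder estimates show that $F$ and $\Psi$ are smooth.

Let $v=(\phi-cy_2)_+$ with $c>0$ small. The function $\phi/y_2$ is positive, tends to zero, and decreases in $|y_1|$ outside a large disc, by its multipole expansion. Hence $\{v>0\}$ is bounded, contains any given bounded part of $\HH$, and has centered intervals as horizontal sections. It follows that
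\[
0\ge\int|\nabla v^\tau|^2-\int|\nabla v|^2\ge2\int j\,(v^\tau-v).
\]
We claim that the last integral is $o(\tau)$. The region where $\Psi$ is close to a nonregular value carries an arbitrarily small part of $\int j$. The rest of $j$ is a finite sum of functions $1_{Q_\gamma}G(\Psi)$, with $G$ smooth and supported above the level of $\gamma$. Put $\Psi^\tau=\Psi+v^\tau-v$. For small $\tau$ and $s\in\supp G$, the sets $Q_\gamma\cap\{\Psi^\tau>s\}$ and $Q_\gamma\cap\{\Psi>s\}$ have the same area, since they stay away from $\gamma$. Taylor's formula for a primitive of $G$ gives $\int_{Q_\gamma}G(\Psi)(\Psi^\tau-\Psi)=O(\tau^2)$. This proves the claim, so $v$ is locally symmetric.

Suppose that (1) fails. Then there are $a<b$ and an open interval of $t$ on which $s(t)=\min_{[a,b]}\Psi(\cdot,t)$ is smaller than $\Psi(a,t)$ and $\Psi(b,t)$. By the strong minimum principle $s(t)$ is not constant, so it is a regular value on a subinterval. For such $t$ let $x_0=\sup\{y_1<a:\Psi(y_1,t)<s(t)\}$. If $\partial_1\Psi(x_0,t)>0$, the first return to the level $s(t)$ is a local minimum of $\Psi(\cdot,t)$, contrary to local symmetry. Thus $\partial_1\Psi(x_0,t)=0$. Since $x_0$ is not a strict local extremum, also $\partial_1^2\Psi(x_0,t)=0$.

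Near regular levels $z=\partial_1\Psi$ solves $\Delta z+F'(\Psi)z=0$. It does not vanish on an open set: by unique continuation, either a closed level curve would be horizontal, or $\phi$ would be independent of $y_1$ near infinity. So the common zeros of $z$ and $\nabla z$ are isolated. By Sard's theorem on the curves $\{z=0\}$, the set $\{z=\partial_1z=0\}$ has null projection on the $y_2$-axis. This is a contradiction.

(2) Suppose that $0\le t<d$ and $\Psi\le0$ on the line $y_2=t$. Every closed level curve in $W$ lies on one side of this line, so $\int_{y_2>t}j\,\partial_2\Psi=0$. Let $\tilde\phi$ be the bounded harmonic extension of $\phi(\cdot,t)$ to $y_2>t$, and put $q=\partial_2(\phi-\tilde\phi)(\cdot,t)>0$. The Rellich identity for $\phi-\tilde\phi$ and Green's formula give
\begin{equation}\label{force}
0=\int_\R q\big(\tfrac12q+\partial_2\tilde\phi-1\big)\,dy_1=\tfrac12\int_\R q\,(\partial_2\phi+\partial_2\tilde\phi-2)\,dy_1 .
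\end{equation}
For $t=0$ this and (1) give $\partial_2\phi(0,0)\ge2$. Now let $t>0$. Extend $\Psi_-=\max(-\Psi,0)$ by zero to a subharmonic function on $\R^2$. Then $t-\tilde\phi(y_1,t+s)-\Psi_-(y_1,t-s)$ is bounded and superharmonic in $s>0$ and vanishes at $s=0$, so it is nonnegative. Hence $t-\tilde\phi(y_1,t+s)+\Psi(y_1,t-s)\ge0$ for small $s\geq 0$, with equality at $s=0$. Differentiating, $\partial_2\phi+\partial_2\tilde\phi\le1$ on the line, which contradicts \eqref{force}.

(3) By (1) and (2), $\HH\setminus\overline W$ is connected and simply connected. There $-\Psi$ is harmonic, vanishes on the boundary, and equals $y_2+O(1)$. It is therefore the imaginary part of a conformal map onto $\HH$.
\end{proof}

\begin{lemma}\label{Lcomp}
For positive $\sigma$-equilibria, $\|j\|_{L^\infty}$ and $\sup_W|y|$ are bounded by absolute constants. Consequently the pairs $(\sigma,\phi)$ form a compact subset of $[0,1]\times C^1(\overline\HH)$.
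\end{lemma}

\begin{proof}
\emph{Step 1: amplitude.} Let $M=\max\Psi$. Since $-\Delta\Psi\ge\Psi/2$ in $W$, the set $W$ contains no disc of radius $4$. The area of a Jordan domain is at most its inradius times its perimeter, so $|Q_\gamma|\le4|\gamma|$. By \eqref{jgamma}, $\|j\|_{L^\infty}\le M/2+4\sup_W|\nabla\Psi|$. On the other hand, the gradient estimate for the nonnegative function $M+\rho-\Psi$ on $D_\rho(y)$, $y\in W$, with $\Psi$ extended oddly, gives $|\nabla\Psi(y)|\lesssim1+M/\rho+\rho\|j\|_{L^\infty}$. Taking $\rho$ small,
\begin{equation}\label{jM}
\|j\|_{L^\infty}+\sup_W|\nabla\Psi|\lesssim1+M .
\end{equation}
Suppose that $M\ge1$ is attained at $y^*$. Then $j\ge M/4$ on a disc of fixed radius about $y^*$. Hence $\phi\gtrsim M\log(2+y_2^*)$ on $D_4(y^*+5e_2)$. This disc is not contained in $W$, so
\begin{equation}\label{Md}
M\lesssim\frac{2+d}{\log(2+d)} .
\end{equation}

\emph{Step 2: height.} Suppose that $d\to\infty$ along a sequence, and put $H_d(y)=-\Psi(dy)/d$. These functions are subharmonic, and $(y_2-1)_+-M/d\le H_d\le y_2$. So $\Delta H_d$ has locally bounded mass. By Lemma \ref{Lshape} and Beurling's estimate, the positive parts are uniformly locally H\"older continuous. Thus a subsequence converges locally uniformly, and hence in $H^1_{\rm loc}(\HH)$, to a function $H$ with
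\[
H\ge(y_2-1)_+,\qquad H(0,t)=0\quad\text{for }0<t\le1 .
\]
By \eqref{press}, \eqref{jM}, \eqref{Md} and $\Psi_+\le2j$, the local $L^1$ norm of $P(d\,\cdot)$ is $O((1+M)/d)=o(1)$. So \eqref{press} gives $\dv(\nabla H\otimes\nabla H-\frac12|\nabla H|^2I)=0$. That is, $(\partial_1H-i\partial_2H)^2$ is holomorphic in $\HH$. It does not vanish at $(0,1)$, because $H\ge y_2-1$. Near that point $\nabla H=\pm\nabla\xi$ a.e., with $\xi$ harmonic and $\nabla\xi\ne0$. Therefore $H$ is a function of $\xi$ which is constant on no interval. Then $\xi(0,t)$ is constant for $t<1$, and by analyticity also for $t>1$. This contradicts $H(0,t)\ge t-1$. So $d$, $M$, $j$ and $\nabla\phi$ are bounded.

\emph{Step 3: width.} Let $I=\int_W|\nabla\Psi|^2=\int j\Psi$ and $\mu=\int jy_2$. Then $\int|\nabla\phi|^2=I+\mu$ and $\int_W|\nabla\phi|^2=I+|W|$, so $|W|\le\mu$. The choices $\xi=y$ and $\xi=(y_1,-y_2)$ in \eqref{press} give
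\[
\mu=2\int P,\qquad \mu=\int(\partial_2\phi)^2-(\partial_1\phi)^2 .
\]
Hence $I=2\int(\partial_1\phi)^2$. By \eqref{jgamma}, \eqref{iso} and $|Q_\gamma|\le4|\gamma|$, we have $\int P\le\frac14\int\Psi_+^2+16I\lesssim I$. By Lemma \ref{Lshape}(1),
\[
\mu\lesssim\int(\partial_1\phi)^2\le2\int_0^\infty\|\partial_1\phi(\cdot,t)\|_{L^\infty}\,\phi(0,t)\,dt\lesssim1+\int_1^\infty\min\Big(1,\frac\mu t\Big)\frac{dt}t .
\]
The right side is $O(\log(2+\mu))$, so $|W|\le\mu\lesssim1$. The vertical section of $W$ at $y_1$ has measure at most $|W|/(2|y_1|)$. For $x\in W$,
\[
1<\frac{\phi(x)}{x_2}\lesssim\int_W\frac{dy}{|x-y|},
\]
and the right side tends to zero uniformly as $|x_1|\to\infty$. So $W$ is bounded. Finally, \eqref{equil} and positivity pass to weak limits of $j$.
\end{proof}

\subsection{Isolation of positive equilibria}

\begin{lemma}\label{Liso}
If $\sigma_n$-equilibria $\phi_n$ converge in $C^1(\overline\HH)$ to a positive equilibrium $\phi$, then $\phi_n$ is positive for large $n$.
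\end{lemma}

\begin{proof}
If $\phi=0$, then $\Psi_n$ has no critical points and $j_n=0$. Let $\phi\not\equiv0$. All closed level curves of $\Psi_n$ lie in a fixed disc.

\emph{Step 1.} Let $\Sigma_n$ be the union of $\partial\HH$, the set $\{\Psi\ge\delta_n\}$, and the segment of the $y_2$-axis from $0$ to the top of that set. If $\delta_n\to0$ slowly, Lemma \ref{Lshape} shows that $\Sigma_n$ is connected, that $\Psi_n>0$ on $\Sigma_n\cap\HH$, and that all points of $\{\Psi\ge0\}$ and all critical points of $\Psi_n$ are within $o(1)$ of $\Sigma_n$.

Let $\gamma$ be a closed curve of $\Psi_n$ of level $s<0$. Then $Q=Q_\gamma$ misses $\Sigma_n$. It contains a critical point, so $\gamma$ passes within $o(1)$ of $\Sigma_n$ and $s\ge-o(1)$. The minimum of $\Psi_n$ on $\overline Q$ is $s$ or a critical value, so it is also at least $-o(1)$. Hence $Q$ lies within $o(1)$ of $\Sigma_n$ and has inradius $o(1)$. By \eqref{jgamma}--\eqref{iso}, $\sup_Q|j_n|\lesssim\sup_Q|\Psi_n|$. The torsion function of a simply connected domain is bounded by a constant times the square of the inradius. So $\sup_Q|\Psi_n-s|\le o(1)\sup_Q|\Psi_n|$, and
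\begin{equation}\label{thin}
|\Psi_n-s|\le|s|/2,\qquad |j_n|\lesssim|\Psi_n|\qquad\text{in }Q .
\end{equation}

\emph{Step 2.} By \eqref{thin}, the set $\mathcal N=\{\Psi_n<0\}$ has neither bounded components nor holes. Map it conformally onto $\HH$, fixing infinity. In $\mathcal N$ the function $j_n$ vanishes except within $o(1)$ of $\partial\mathcal N$. By Koebe's theorem, $-\Psi_n$ becomes a positive function $H_n(z)$ which vanishes on $\partial\HH$ and satisfies
\[
|\Delta H_n|\le o(1)\,z_2^{-2}H_n .
\]
Suppose that $H_n$ has a critical point. After a translation and a dilation it is $e_2$, and we normalize $H_n(e_2)=1$.

Let $\omega$ be the harmonic measure of the circular side of a half-disc based on $\partial\HH$. Since $|\nabla\omega|\gtrsim\omega/z_2$, the function $\omega^{2/3}$ is a supersolution. The comparison principle holds by Hardy's inequality, so $H_n\le\omega^{2/3}\sup H_n$ in the half-disc. Harnack's inequality gives $H_n\le C_\rho z_2^{-N}$ for $|z|<\rho$ and some $N$. Consider a maximum point of $(\rho-|z|)^NH_n(z)$. The first bound forces $z_2\gtrsim\rho-|z|$ there, and the second then bounds the maximum. Thus $H_n\le C_\rho z_2^{2/3}$ for $|z|<\rho/4$, for every $\rho$. A subsequence converges in $C^1_{\rm loc}$ to a positive harmonic function vanishing on $\partial\HH$, that is, to $z_2$. This contradicts $\nabla H_n(e_2)=0$.

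So there are no closed curves of negative level, and $j_n=0$ a.e.\ on $\{\Psi_n\le0\}$.

\emph{Step 3.} Suppose that a closed curve of positive level has sign $-$. Let $s_0$ be the minimum of $\Psi_n$ inside it. Then $s_0\ge0$, as $\mathcal N$ is connected and unbounded. A minimum point is surrounded by curves of sign $-$ with levels $s\searrow s_0$. If $s_0>0$, the two sides of \eqref{flux} have opposite signs for $s$ near $s_0$. If $s_0=0$, the interiors of these curves miss $\Sigma_n$ for small $s$. Then \eqref{thin} holds as in Step 1, which contradicts $s_0=0$. So all signs are $+$, and $j_n\ge0$.
\end{proof}

\subsection{A homotopy to a problem without solutions}
Let $\chi_0$ be a smooth, radial, nonincreasing cutoff which equals $1$ on $D_{R_0}$. By Lemma \ref{Lcomp} we can take $R_0\ge6$ so large that $\phi\le y_2/2$ outside $D_{R_0}$ for all positive equilibria. For $\lambda\le1$ put
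\begin{equation}\label{f}
\sigma=\lambda_+,\qquad f=\chi_0\big(\tfrac12(1-\sigma)\Psi_++\lambda_-y_2\big).
\end{equation}
Let $\K$ be the set of pairs $(\lambda,\phi)$ such that $\lambda\ge0$ and $\phi$ is a positive $\sigma$-equilibrium, or $\lambda\le0$ and $\phi=G_\HH f$. Note that $(1,0)\in\K$.

\begin{lemma}\label{LK}
The two definitions agree at $\lambda=0$, and $\K$ is compact in $\R\times C^1(\overline\HH)$. In particular, there is $\lambda_*$ such that $\lambda\ge1-\lambda_*$ on $\K$.
\end{lemma}

\begin{proof}
Let $\lambda\le0$ and $\phi=G_\HH f\not\equiv0$. As in \cite{Bur}, regard $w=\phi/y_2$ as a function on $\R\times\R^3$. It is positive, tends to zero, and solves $-\Delta w=\chi_0(\frac12(w-1)_++\lambda_-)$ in $\R^4$. By the method of moving planes \cite{GNN}, it is radial and decreasing.

Let $j_{1,1}=3.83\ldots$ be the first zero of the Bessel function $J_1$. If $\lambda=0$, then $w-1$ is a positive multiple of $J_1(r/\sqrt2)/r$ up to the radius $\sqrt2j_{1,1}<6$, and is negative beyond it. So $j=\Psi_+/2$, and $\phi$ is a positive $0$-equilibrium. The converse follows from \eqref{jgamma} and the choice of $\chi_0$.

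Let $e\ge0$ be the first Dirichlet eigenfunction of the ball of radius $6$ in $\R^4$. Its eigenvalue is $j_{1,1}^2/36<\frac12$. Testing the equation with $e$ gives $\int we+\lambda_-\lesssim1$. This bounds the mass of $\Delta w$, and elliptic estimates give compactness.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S4}

Fix $R$ such that $\supp\chi_0\subset D_{R/3}$ and $|\nabla\phi|\le\frac18$ outside $D_{R/3}$ for all $(\lambda,\phi)\in\K$. Let $\chi_1$ be a radial cutoff which equals $1$ on $D_R$ and is supported in $D_{2R}$. With the notation \eqref{not} and \eqref{f}, put
\[
a=1-(1-\sigma)\chi_1,\qquad m=j-f,\qquad J'=\curl U+fe_3,\qquad \lambda\in[-\lambda_*,1].
\]
For finite $A$ we replace $\Psi_+$ in $f$ by a smooth function of $\Psi$ within $1/A$ of it. We study the equation
\begin{equation}\label{hom}
(\nabla^\perp(ag),ak)+\curl\big(J'+AJ'\times(e_1+U)\big)=0\qquad\text{in }K .
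\end{equation}
For $\lambda=1$ this is the equation for the profile in \eqref{ansatz}. In components it reads
\begin{align}
&ag+m=A\{\Psi,\beta\},\label{P1}\\
&\int ak\zeta+\nabla\beta\cdot\nabla\zeta+Am\{\Psi,\zeta\}+A\beta\{\zeta,\beta\}=0,\qquad\zeta\in C_c^\infty(\overline K).\label{P2}
\end{align}
Let $w$ have bounded support and be locally a function of $\Psi$. The choice $\zeta=w\beta$ gives an identity without $A$:
\begin{equation}\label{EI}
\int w(m^2+|\nabla\beta|^2)+wa(mg+\beta k)+w'\beta\nabla\Psi\cdot\nabla\beta+w'\beta^2(ag+m)=0 .
\end{equation}
In this section constants may depend on $\kappa$, unless they are called absolute.

\subsection{Functional setting}
Let $p>2$, and let $\ep=\ep(\kappa)\in(0,\frac12)$ be as in Lemma \ref{Lext} below. Let $\X$ be the space of symmetric admissible fields on $K$ with
\[
\|U\|_\X=\|\jr^{-4}U\|_{W^{1,p}}+\|\jr^\ep Z\|_{H^1}<\infty .
\]
Put $\Gamma_t=K\cap\{y_2=t\}$. Along rays, $\partial_rU=2Z/r$ and $\partial_r(r\nabla U)=2\nabla Z$. We integrate from a suitable segment $\Gamma_t$ with $L<t<2L$, and use the trace theorem on rays. For $L\ge1$ this gives
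\begin{equation}\label{rays}
\sup_{y_2>L}|U|+\sup_{t>L}t^{1/2}\|\nabla U\|_{L^2(\Gamma_t)}\lesssim\|\nabla U\|_{L^2(L<y_2<2L)}+\|r^\ep Z\|_{H^1(y_2>L)} .
\end{equation}
Here Poincar\'e's inequality applies because no nonzero constant field is admissible and symmetric. The same integration shows that $U$ converges uniformly along rays, at the rate $r^{-1/2}$. Hence the seminorm $[U]=\|U\|_{L^\infty}+\|\jr^{-1}Z\|_{L^2}$ is compact on $\X$.

Solutions $U\in\X$ of \eqref{hom} are smooth on $\overline K\setminus\{0\}$. Indeed, eliminating $m$ from \eqref{P2} gives a scalar elliptic conormal problem for $\beta$ with H\"older coefficients, and one applies Schauder estimates to it and to \eqref{P1} in turn.

\begin{lemma}\label{LFred}
Fix $A$ and $\Lambda$, and let $p$ be close enough to $2$. Then \eqref{hom} is equivalent to $F(\lambda,U)=0$, where $F(\lambda,\cdot)$ is a smooth family of Fredholm maps of index zero from $\{U\in\X:\|U\|_{L^\infty}<\Lambda\}$ to $\X$. The derivative $D_UF(1,0)$ is invertible. A set of zeros is precompact if $U$ is bounded in $H^1_{\rm loc}(\overline K)$ and $r^\ep Z$ is bounded in $H^1(y_2>L)$ for some $L$.
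\end{lemma}

\begin{proof}
We reparametrize $\lambda$ so that $\lambda_\pm$ are smooth. Put $E^\bullet=\frac12(y\cdot\nabla E+E)$. Let $\mathcal E$ be the space of fields, with the parity of $\curl U$, normed by $\|\jr^{-4}E\|_{L^p}+\|\jr^\ep E^\bullet\|_{L^2}$. Let $c=\theta A(e_1+U)$ with $\theta\in[0,1]$, and let $V\in\X$ solve
\begin{equation}\label{lin}
Z_V+\curl(\curl V+\curl V\times c+E)=0,\qquad Z_V=\tfrac12y\cdot\nabla V .
\end{equation}
Differentiating along $y$, we obtain
\begin{equation}\label{lind}
Z_V+\tfrac12y\cdot\nabla Z_V+\curl\big(\curl Z_V+\curl Z_V\times c+\theta A\curl V\times Z+E^\bullet\big)=0 .
\end{equation}
We test with $\jr^{2\ep}Z_V$. The first two terms contribute at least $\frac{1-\ep}2\|\jr^\ep Z_V\|^2_{L^2}$, and the terms with a derivative on the weight gain a factor $\jr^{-1}$. By \eqref{rays},
\[
\|r^\ep\curl V\times Z\|_{L^2(y_2>L)}\lesssim L^{-1/2}\|V\|_\X\|U\|_\X .
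\]
On $y_2<L$ we use \eqref{Meyers}. Summing \eqref{Meyers} over unit discs also bounds the first part of $\|V\|_\X$. Altogether
\begin{equation}\label{apri}
\|V\|_\X\le C(\|E\|_{\mathcal E}+[V]),\qquad C=C(A,\Lambda,\|U\|_\X).
\end{equation}
If $c$ is constant and $E=0$, testing \eqref{lind} with $Z_V$ gives $Z_V=0$. Then $V$ is constant, so $V=0$.

For $c=0$, \eqref{lin} is solvable for every $E\in\mathcal E$. First, \eqref{lind} is coercive, so Lions' theorem gives a solution $Z'\in H^1$, and the test above gives the weighted bound. Next solve $Z'+\curl(\curl V+E)=0$ in $K\cap D_3$. The potential and the third component of $\frac12y\cdot\nabla V-Z'$ are harmonic, with Dirichlet and Neumann conditions on the sides. Since the angle of $K$ is less than $\pi$, and by symmetry, this field is a series of homogeneous terms of positive degree. We remove it by correcting $V$ term by term, and then extend $V$ along rays by $\frac12y\cdot\nabla V=Z'$. The error in \eqref{lin} is homogeneous and vanishes near $0$, so it is zero. By \eqref{rays} and \eqref{Meyers}, we obtain a bounded operator $V=\mathcal SE$ from $\mathcal E$ to $\X$.

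Since $k$ is odd, $(\nabla^\perp((a-1)g),(a-1)k)=\curl E_0$ for a compactly supported $E_0$, linear in $U$, with $\|E_0\|_{H^1}\lesssim[U]$. Put
\[
N(U)=E_0+fe_3+AJ'\times(e_1+U),\qquad F=U-\mathcal SN(U).
\]
The product estimates above show that $N:\X\to\mathcal E$ is smooth, and that $DN(U)V-A\curl V\times(e_1+U)$ is bounded by $\delta\|V\|_\X+C_\delta[V]$ for any $\delta>0$. Applying \eqref{apri} to $\theta\mathcal SDN(U)V$ gives
\begin{equation}\label{semi}
\|V\|_\X\lesssim\|V-\theta\mathcal SDN(U)V\|_\X+[V].
\end{equation}
So these operators are semi-Fredholm for $0\le\theta\le1$, and they have index zero. The derivative $D_UF(1,0)$ is injective by the uniqueness for constant $c$.

For zeros as in the statement, \eqref{Meyers} bounds $U$ in $W^{1,p}_{\rm loc}$. A localized test of \eqref{lind} then bounds $Z$ in $H^1_{\rm loc}$, because $\curl U\times Z$ is of lower order. So the set is bounded in $\X$. The principal part of $N$ is quadratic, so \eqref{semi} at the midpoint applies to the difference of two zeros. This gives precompactness.
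\end{proof}

\subsection{Estimates for large $A$}
From now on constants do not depend on $A$ or $p$. The first lemma is a hole-filling argument; compare \cite{Fre}.

\begin{lemma}\label{Lhole}
Let $A\ge1$, and let $U\in\X$ solve \eqref{hom}. Let $y\in\overline K\cap D_L$ and $\rho\le1$. Let $c$ be the mean of $U$ on $K\cap D_\rho(y)$, and $e=\rho+\int_{K\cap D_\rho(y)}|\nabla U|^2$. Then
\[
|U(y)-c|\lesssim\sqrt{A(1+|c|)e}+Ae,
\]
with a constant depending on $L$ and $\|U\|_{H^1(K\cap D_{L+1})}$.
\end{lemma}

\begin{proof}
We approach $y$ through discs of radii $\rho_n\simeq2^{-n}\rho$, in at most three concentric families, centered at the vertex, on a side, and at $y$. Let $e_n$ be the integral of $|\nabla U|^2$ over the $n$th disc. On the $n$th annulus choose a constant field $c_n$, with zero normal component on the sides that the annulus meets, for which Poincar\'e's inequality holds. Put $b=1+\sup_n|c_n|+\sqrt e$, which is finite.

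Test \eqref{hom} with the field obtained by cutting off the potential and the third component of $U-c_n$. The Hall term $\curl U\times(e_1+U)$ contributes only on the annulus, so
\[
e_{n+1}\le CAb\,(e_n-e_{n+1}+\rho_n).
\]
Hence $e_n\lesssim e\exp(-n/(CAb))$. Summing $|c_{n+1}-c_n|\lesssim(e_n-e_{n+2})^{1/2}$ in blocks of length $Ab$ gives $\sup_n|c_n-c|\lesssim\sqrt{Abe}$. Thus $b\lesssim1+|c|+Ae$, and the lemma follows.
\end{proof}

Let $\ell\ge10R$ be a large number, and put $S=K\cap\{\ell<y_2<8\ell\}$.

\begin{lemma}\label{Ltrans}
Suppose that, as $A\to\infty$, solutions $U\in\X$ of \eqref{hom} converge weakly in $H^1_{\rm loc}(\overline K)$ to $U_\infty$. Suppose that $\beta_\infty=j_\infty=0$ and $|\nabla\phi_\infty|\lesssim r^{-2}$ outside $D_{2R}$. If $\ell$ is large, then $U\to U_\infty$ in $H^1(S)\cap L^\infty(S)$.
\end{lemma}

\begin{proof}
Inside $\{2R<y_2<11\ell\}$ define the strips
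\[
S_i=\{(\tfrac12-2^{-i-2})\ell<-\Psi<(9+2^{-i})\ell\},\qquad e_i=\|j\|_{L^2(S_i)}+\|\beta\|_{H^1(S_i)} .
\]
By \eqref{EI} and compactness, $e_0\to0$. We claim that
\begin{equation}\label{DG}
e_{i+1}\le C^{i+1}e_i^{33/32}\qquad\text{as long as }e_i\ge A^{-2/3}.
\end{equation}
In the proof of the claim $e=e_i$, and $\lesssim$ allows a factor $C^{i+1}$. We use a few intermediate strips between $S_i$ and $S_{i+1}$. They are at distances at least $C^{-i-1}$ from one another, as $\Psi$ is uniformly H\"older continuous.

Let $\xi$ be an even cutoff in $S_i$, and write $\Psi=\Psi^v+\phi^f$ with $\phi^f=G_K(\xi j)$. On a smaller strip $\Psi^v$ is harmonic, and
\[
|\nabla\Psi^v+e_2|\le C\ell^{-2}+o(1)+\sum_{n\le i}C^{n+1}e_n .
\]
By induction this is much smaller than $\kappa$. So the level curves of $\Psi^v$ cross $K$ and are transversal to its sides. For $\zeta\in C^1$ supported in this strip, we can solve $\{\Psi^v,q\}=\zeta$ with $\|q\|_{C^1}\lesssim\|\zeta\|_{C^1}$. If $\zeta$ is odd, we can take $q=0$ on both sides. Testing \eqref{P2} and \eqref{P1} with $q$ gives
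\begin{equation}\label{weakn}
\Big|\int j\zeta\Big|\lesssim e\big(A^{-1}+\|\nabla\phi^f\|_{L^2}+\|\xi\beta\|_{L^2}\big)\|\zeta\|_{C^1},\qquad \Big|\int\beta\zeta\Big|\lesssim(A^{-1}+e^2)\|\zeta\|_{C^1}.
\end{equation}
Both are $O(e^{3/2}\|\zeta\|_{H^3})$. By interpolation, for a smaller cutoff $\xi'$,
\[
\|\xi'j\|_{(H^1)^*}+\|\xi'\beta\|_{L^2}\lesssim e^{9/8},\qquad \|\xi'\beta\|_{L^4}\lesssim e^{17/16}.
\]
Repeating the argument with $\xi'$ in place of $\xi$ gives $|\int j\zeta|\lesssim e^{17/8}\|\zeta\|_{C^1}$. Now use \eqref{EI} with $w=1$ on $S_{i+1}$. The function $w(\Psi)g$ is the corresponding smooth expression in $\Psi^v$ plus an error $O(e)$ in $H^1$. Hence $|\int wjg|\lesssim e^{17/8}$. The other terms are $O(e^{33/16})$. This proves \eqref{DG}.

Since $e_0\to0$, \eqref{DG} gives $\|j\|_{L^2}+\|\beta\|_{H^1}\le A^{-2/3}$ on $\bigcap S_i$. Near $S$, therefore, $U$ is the sum of a harmonic field converging smoothly to $U_\infty$ and a field of size $O(A^{-2/3})$ in $H^1$. The means of the second field on discs of radius $\rho=A^{-2}$ are $O(A^{-2/3}\sqrt{\log A})$. Lemma \ref{Lhole}, in which now $Ae\lesssim A^{-1/3}$, gives the uniform convergence.
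\end{proof}

We now prove the estimate at infinity. Put
\[
\mathsf N^2=\int_{y_2>4\ell}r^{2\ep}(|Z|^2+|\nabla Z|^2)+\int_{4\ell<y_2<8\ell}|\nabla U|^2,\qquad \mathsf n=\|r^{1+\ep}\nabla U\|_{L^2(S)}+\|rU\|_{L^\infty(S)} .
\]

\begin{lemma}\label{Lext}
There are $\ep,\delta,C>0$, depending only on $\kappa$, such that every solution $U\in\X$ of \eqref{hom} with $\mathsf N\le\delta$ and $\mathsf n\le\delta$ satisfies $\mathsf N\le C\mathsf n$.
\end{lemma}

\begin{proof}
We work in $y_2>\ell$, where $a=1$ and $f=0$. By \eqref{rays}, $|U|\lesssim\delta$. Sobolev's inequality on dyadic strips, with the weight $r^\ep$, gives $|g|\lesssim\delta$. In particular $-\Psi\simeq y_2\simeq r$. Let $\vartheta$ be a cutoff function of $-\Psi$ which is $0$ below $2\ell$ and $1$ above $3\ell$. With $J=\curl U$, put
\[
w=\vartheta^4|\Psi|^{2\ep},\qquad z=|Z|+\frac{|g|}r,\qquad \mathsf e=z(|g|+|J|)+|g||J|,\qquad Y^2=\int w(z^2+|\nabla Z|^2).
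\]

\emph{Step 1: the nonlinear terms.} We claim that
\begin{equation}\label{cubic}
\int w\,(\mathsf e^2+z^3)\le C_\ep\delta\,(Y+\mathsf n)^2 .
\end{equation}
The term $z^3$ is bounded by Ladyzhenskaya's inequality and $\|z\|_{L^2}\lesssim\delta$. For $t>4\ell$ we use $\|J\|^2_{L^2(\Gamma_t)}\lesssim\delta^2/t$ from \eqref{rays}, together with $\sup_{\Gamma_t}z\lesssim\|z\|_{H^1(\Gamma_t)}$ and $\sup_{\Gamma_t}g^2\lesssim t\|\nabla g\|^2_{L^2(\Gamma_t)}$. In $S$, the one-dimensional Sobolev inequality along rays and along segments gives
\[
\sup_t\|r^\ep\vartheta J\|^2_{L^2(\Gamma_t)}+\int_\ell^{8\ell}\sup_{\Gamma_t}(r^\ep\vartheta z)^2\,dt\lesssim\mathsf n(Y+\mathsf n).
\]
This proves \eqref{cubic}.

\emph{Step 2: the commuting vector field.} Since $y\cdot\nabla\Psi=\Psi+2g$, the field
\[
X=\rho\,y,\qquad\rho=\frac{\Psi}{\Psi+2g},
\]
satisfies $X\cdot\nabla\Psi=\Psi$. It is tangent to $\partial K$, and $|X-y|\lesssim|g|$, $|\nabla(X-y)|\lesssim z$. Write $\dot F=X\cdot\nabla F$. We have
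\begin{equation}\label{alg}
\dv(X\{F,G\})=\{\dot F,G\}+\{F,\dot G\},\qquad \Psi\{F,G\}=\dot F\{\Psi,G\}-\dot G\{\Psi,F\}.
\end{equation}
The first identity and \eqref{P1} give
\begin{equation}\label{D1}
A\{\Psi,\dot\beta\}=\mathcal R:=\dv\big(X(g+j)\big)-(g+j).
\end{equation}
Put $\mathcal D=(\dv X)I-\nabla X-\nabla X^T=O(z)$. Testing \eqref{P2} with $-\dot\zeta$ gives
\[
\int\dv(Xk)\zeta+(\nabla\dot\beta+\mathcal D\nabla\beta)\cdot\nabla\zeta+A(X\cdot\nabla j+j)\{\Psi,\zeta\}+A\dot\beta\{\zeta,\beta\}+A\beta\{\zeta,\dot\beta\}=0 .
\]
We take $\zeta=w\dot\beta$. This is justified by truncating $w$ at large values of $-\Psi$, since $U\in\X$. By \eqref{P1}, \eqref{alg} and \eqref{D1}, all factors $A$ disappear:
\begin{equation}\label{key}
\begin{split}
&\int w\dot\beta\dv(Xk)+(\nabla\dot\beta+\mathcal D\nabla\beta)\cdot\nabla(w\dot\beta)+w(X\cdot\nabla j+j)\mathcal R\\
&\qquad+\int w'\dot\beta^2(g+j)+w'\beta\dot\beta\,\mathcal R+\frac{w\dot\beta}{\Psi}\big((g+j)X\cdot\nabla\dot\beta-\dot\beta\,\mathcal R\big)=0 .
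\end{split}
\end{equation}

\emph{Step 3: coercivity.} We have $\dot\beta=2\rho k$, $Xk=\frac12y\dot\beta$, $|\dot\beta|/r\lesssim|J|$ and $\nabla\dot\beta=2\rho\nabla k+O(\mathsf e)$. Since $y\cdot\nabla j+j=-2\Delta g$, we also have
\[
X\cdot\nabla j+j=-2\rho\Delta g+(1-\rho)j,\qquad \mathcal R=-2\rho\Delta g+y\cdot\nabla g+g+O(\mathsf e),\qquad|1-\rho|\lesssim\frac{|g|}r .
\]
Both $g$ and $y\cdot n$ vanish on $\partial K$. So, up to errors $O(\int r|\nabla w|z^2)$,
\[
\int w\dot\beta\dv(Xk)=\frac12\int w\dot\beta^2,\qquad-2\int w\,\Delta g\,(y\cdot\nabla g+g)=2\int w|\nabla g|^2 .
\]
The sides are flat, so $\int w(\Delta g)^2=\int w|\nabla^2g|^2+O(\int|\nabla w|z|\nabla Z|)$. With Poincar\'e's inequality for $g$ on $\Gamma_t$, \eqref{key} yields
\[
Y^2\lesssim\mathsf n^2+\int w\big(\mathsf e(z+|\nabla Z|+\mathsf e)+z^3\big)+\int|\nabla w|\,z\,(rz+|\nabla Z|+\mathsf e).
\]
Finally, $r|\nabla w|\lesssim\ep w+w^{1/2}r^\ep1_S$. By \eqref{cubic},
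\[
Y^2\le C\mathsf n(Y+\mathsf n)+(C\ep+C_\ep\sqrt\delta)(Y+\mathsf n)^2 .
\]
We choose $\ep$ and then $\delta$ small, and obtain $\mathsf N\lesssim Y+\mathsf n\lesssim\mathsf n$.
\end{proof}

\subsection{The degree argument}
Extend stream functions by zero outside their domains. Let $\mathcal O\subset[-\lambda_*,1]\times\X$ be the open set defined by
\begin{enumerate}
\item[(O1)] $\operatorname{dist}((\lambda,\phi),\K)<\delta_0$ in $\R\times H^1(D_{4R})$;
\item[(O2)] $\|\nabla\phi^{\rm mid}\|_{L^2}<\delta_1$, where $\phi^{\rm mid}=G_K(j1_{\{r>R,\ y_2<8\ell\}})$;
\item[(O3)] $\|\beta\|_{L^2(y_2<8\ell)}<1$;
\item[(O4)] $\mathsf N<\delta$.
\end{enumerate}
The constants are chosen in the following order: a small absolute $\delta_0<1$; then $\kappa$ small; then $\ep,\delta$ as in Lemma \ref{Lext}; then $\ell$ large; then $\delta_1$ small.

\begin{proposition}\label{Pbdry}
If $\kappa<\kappa_0$ and $A\ge A_0(\kappa)$, then \eqref{hom} has no solution on the boundary of $\mathcal O$ relative to $[-\lambda_*,1]\times\X$.
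\end{proposition}

\begin{proof}
\emph{Step 1: the limit $A\to\infty$.} Fix $\kappa$, and take solutions in $\overline{\mathcal O}$ with $A\to\infty$. By (O4) and \eqref{rays}, $|U|\lesssim\delta$ for $y_2>4\ell$. The function $\phi-\phi^{\rm mid}$ is harmonic in $\{r>R,\ y_2<8\ell\}$ and is controlled near both ends of this region. So $\phi$ is bounded in $H^1_{\rm loc}(\overline K)$. Then \eqref{EI}, with $w=1$ on $y_2\le4\ell$, bounds $U$ in $H^1_{\rm loc}(\overline K)$. Let $(\lambda,\phi,\beta)$ now denote a weak limit. We call it a \emph{wedge limit}.

By \eqref{P1}, $\{\Psi,\beta\}=0$ and $m+ag$ has zero mean. Each negative level of $\Psi$ meets $\partial K$ in two symmetric points, so it has one arc, which is symmetric. As $\beta$ is odd, it vanishes on the arcs. The coarea formula then gives $\int\beta^2\{\Psi,\zeta\}=0$ for all $\zeta\in C_c^\infty(\overline K)$. Integrating by parts, we find that $\beta=0$ on $\partial K$. Hence $\int\beta\{\zeta,\beta\}=0$, and \eqref{P2} gives $\int m\{\Psi,\zeta\}=0$ for these $\zeta$. Thus
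\begin{equation}\label{mlim}
m=\beta=0\ \text{ on arcs},\qquad m=-\langle ag\rangle_\gamma\ \text{ on closed curves}.
\end{equation}
All level curves which meet $y_2\ge5\ell$ are arcs, so $j=0$ there. The harmonic function $\phi-G_Kj$ vanishes on $\partial K$ and grows at most linearly. Since the angle of $K$ is less than $\pi$, it is zero. So $\phi=\phi^{\rm in}+\phi^{\rm mid}$, where $\phi^{\rm in}=G_K(j1_{D_R})$.

\emph{Step 2: closed curves lie in $D_R$.} By \eqref{mlim} and Jensen's inequality,
\begin{equation}\label{L6}
\|j\|_{L^6}\le\|f\|_{L^6}+\|g\|_{L^6(y_2<5\ell)} .
\end{equation}
The right side is at most $C(\kappa,\ell)$. By (O2) and interpolation, $\phi^{\rm mid}$ is as small as we wish in $C^1(\overline K)$ if $\delta_1$ is small. By (O1) and the barrier $y_2/r^2$, we have $|\phi^{\rm in}|+r|\nabla\phi^{\rm in}|\le C/r$ for $r\ge2R$, with $C$ absolute. Then \eqref{L6} and the Gagliardo--Nirenberg inequality give $\|j\|_{L^6}\le C(1+\|j\|_{L^6}^{2/3})$. So $\|j\|_{L^6}$ is bounded by an absolute constant.

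By interpolation with (O1), if $\delta_0$ is small, $|\nabla\phi^{\rm in}|\le\frac15$ for $R/3\le r\le2R$. The maximum principle, with reflection in the sides, extends this bound to $r\ge2R$. So $|\nabla\phi|\le\frac14$ outside $D_{R/3}$. A level curve through a point with $r\ge R$, followed in the direction of increasing $|y_1|$, is therefore a graph of slope at most $\frac13$ which reaches $\partial K$. We conclude that
\begin{equation}\label{vac}
j=\beta=0\ \text{ outside }D_R,\qquad \phi^{\rm mid}=0 .
\end{equation}
Passing to the limit in \eqref{EI} now gives
\begin{equation}\label{EIlim}
\int m^2+|\nabla\beta|^2\le-\sigma\int_{D_R}mg+\beta k .
\end{equation}
So $\|\beta\|_{H^1}$ is bounded by an absolute constant, and $m=\beta=0$ if $\lambda\le0$.

\emph{Step 3: the limit $\kappa\to0$.} Take wedge limits with $\kappa\to0$. Along a subsequence, $j$ converges weakly in $L^6$, $\phi$ strongly in $H^1(D_{4R})$, and $\beta$ strongly in $L^2$. The limit satisfies $\phi=G_\HH j$ and $\{\Psi,m\}=\{\Psi,\beta\}=0$, and $m+\sigma g$ has zero mean.

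If $\lambda\le0$, then $m=\beta=0$ by \eqref{EIlim}, so $(\lambda,\phi)\in\K$. Let $\lambda>0$. By (O1), \eqref{vac} and the $L^6$ bound, the $C^1$ distance from $\phi$ to the positive equilibria tends to zero with $\delta_0$. For small $\delta_0$ we then have $\chi_0\Psi_+=\Psi_+$, so $\phi$ is a $\sigma$-equilibrium. By Lemmas \ref{Lcomp} and \ref{Liso} it is positive. Its closed level curves are symmetric by Lemma \ref{Lshape}, so the odd function $\beta$ vanishes. In both cases $(\lambda,\phi)\in\K$ and $\beta=0$. Hence there is $\kappa_0$ such that every wedge limit with $\kappa<\kappa_0$ satisfies (O1) and (O3) strictly.

\emph{Step 4.} Fix $\kappa<\kappa_0$, and consider the sequence of Step 1. The quantities in (O1)--(O3) converge. By \eqref{vac} and Step 3, these three inequalities are strict for large $A$. The limit satisfies $|U|+r|\nabla U|\lesssim r^{-2}$ outside $D_{2R}$. By Lemma \ref{Ltrans}, $\limsup\mathsf n\lesssim\ell^{\ep-1}$. If $\ell$ is large, Lemma \ref{Lext} gives $\mathsf N\le\delta/2$ for large $A$. So the sequence eventually lies in $\mathcal O$.
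\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Fix $A\ge A_0(\kappa)$. By Step 1 above, Lemma \ref{Lhole} and \eqref{rays}, the solutions in $\overline{\mathcal O}$ satisfy $\|U\|_{L^\infty}\le\Lambda-1$, with $\Lambda$ independent of $p$. Choose $p$ by Lemma \ref{LFred}. By that lemma and Proposition \ref{Pbdry}, the zero set of $F$ in $\mathcal O\cap\{\|U\|_{L^\infty}<\Lambda\}$ is compact. The slice at $\lambda=-\lambda_*$ is empty by Lemma \ref{LK}. So the degree at $\lambda=1$ is zero modulo $2$. Since $U=0$ is a nondegenerate zero at $\lambda=1$, there is another zero $U\ne0$. If $\curl U=0$, then \eqref{hom} gives $Z=0$ and hence $U=0$. So $\curl U\not\equiv0$.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S5}

We construct the solution on $[t_0,0)$ with $\tau_0=-t_0$ small, and write $\tau=-t$. For the electron MHD one puts $u=0$ throughout. Let $B_*(x,t)=\BB(x/\sqrt\tau)$ be given by Theorem \ref{T2}. For an admissible field put $\chi\star(\nabla^\perp\phi,b)=(\nabla^\perp(\chi\phi),\chi b)$. Fix radial cutoffs $\chi,\chi'$, supported in a disc in which $\Omega$ and $K$ coincide, with $\chi=1$ near $0$ and $\chi'=1$ near $\supp\chi$. Define
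\[
B^\sharp=Ae_1+\chi'\star(B_*-Ae_1),\qquad\Lambda=1+\sup|B^\sharp|+\sup|\BB|,\qquad\varrho(x,t)=|x|+\sqrt\tau .
\]
Since $\BB$ converges uniformly along rays, $B_*$ and $B^\sharp$ are uniformly continuous at the parabolic scale $\varrho$. Fix $p>2$ as in Lemma \ref{Lmax} and Theorem \ref{T2}, and $q$ with $\alpha=1-2/p-2/q>0$. The initial data are
\begin{equation}\label{data}
u(t_0)=0,\qquad B(t_0)=B^\sharp(t_0)+v_0+\delta\,v(x/\sqrt{\tau_0}).
\end{equation}
Here $\delta$ is a new small constant. The field $v$ ranges over a bounded subset of a finite-dimensional space of smooth, compactly supported, symmetric admissible fields. The symmetric admissible field $v_0$ is chosen so that $\|v_0\|_{W^{1,p}}\le\tau_0$ and $B^\sharp(t_0)+v_0\in C^\infty(\overline\Omega)$. This is possible because smooth fields are dense in $\mathcal V_p$.

\subsection{Local theory}
Let $\mathbb A$ be the Stokes operator, acting on $u_3$ as the Dirichlet Laplacian. Since $D(\mathbb A^{1/4})\subset L^4$,
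\[
\|u(t)\|_{L^4}\lesssim\int_{t_0}^t(t-t')^{-3/4}\big(\|u\|^2_{L^4}+\|B\|^2_{L^4}\big)\,dt' .
\]
So $\|u\|_{L^4}\le1$ as long as $|B|\le\Lambda$, if $\tau_0$ is small. In the same way $u$ is a Lipschitz function of $B\in L^\infty$, and $u\times B$ is a lower order term in Lemma \ref{Lmax}. The contraction argument for quasilinear equations \cite[Chapter 5]{PS} gives a strong solution, with $B-Ae_1$ in the maximal regularity space. It is symmetric and depends continuously on $v$. It can be continued as long as $|B|$ stays below $\Lambda$ and the trace norm of $B-Ae_1$ stays bounded.

\begin{lemma}\label{LHolder}
There are $\theta_0\in(0,1)$ and $c,C>0$, independent of $t_0$ and $\delta\le1$, with the following property. If $|B-B^\sharp|\le\theta_0$ on $[t_0,t_1)$, $t_1<0$, then the solution continues beyond $t_1$. Moreover, $B$ and $B^\sharp$ have $C^{\alpha,\alpha/2}$ seminorm at most $C\varrho^{-\alpha}$ on the backward cylinder of radius $c\varrho$ at each point, intersected with $\Omega\times[t_0,t_1]$.
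\end{lemma}

\begin{proof}
For small $c$, the field $B$ is within $2\theta_0$ of a constant on the doubled cylinder. We cut off the potential and the third component of $B-Ae_1$, subtracting a constant from the potential if the cylinder is interior. After a dilation and a rigid motion, the resulting field $V$ is supported in a part of $\Omega$ of unit size. It solves $\partial_tV+L_BV=\mathcal F$.

The terms in $\mathcal F$ come from $u\times B$ and from the cutoff. They are bounded in $L^\infty\mathcal V_{p'}^*$, because $J+J\times B=\curl B+\dv(B\otimes B)-\frac12\nabla|B|^2$ is a first derivative of a bounded function. If $\theta_0$ is small, Lemma \ref{Lmax} with a constant coefficient and a Neumann series bound $V$ in the maximal regularity space. The same argument applies to $B_*$. This bounds $B^\sharp$, and it bounds the rescaled trace norms of \eqref{data} which are needed when the cylinder reaches $t_0$. Since $\varrho\ge\sqrt{-t_1}$, a finite covering bounds the trace norm on $\Omega$ up to $t_1$.
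\end{proof}

\subsection{The linearized equation}
Let $s=-\log\tau$ and $y=x/\sqrt\tau$. Let $\mathcal H$ be the space of symmetric admissible fields in $L^2(K,\jr^{-2N}dy)$, with norm $\|\cdot\|$. The linearization at $\BB$ is
\begin{equation}\label{linz}
\partial_sw+\tfrac12y\cdot\nabla w+\curl\big(\curl w+\curl w\times\BB+\curl\BB\times w\big)=0 .
\end{equation}
By \eqref{Meyers}, $\curl\BB$ is bounded in $L^p$ on unit discs. Testing \eqref{linz} with $\jr^{-2N}w$ gives
\[
\frac{d}{ds}\|w\|^2+\|\curl w\|^2\le\Big(C_0-\frac N2\Big)\|w\|^2+C_N\int_{r<C_N}|w|^2,
\]
where $C_0$ does not depend on $N$. Fix $N\ge2C_0+4$, and let $\mathcal T_0$ be the time-one map. By the Aubin--Lions lemma, $\|\mathcal T_0w\|$ is at most $e^{-1}\|w\|$ plus a compact seminorm. So the essential spectral radius of $\mathcal T_0$ is at most $e^{-1}$.

Choose $\gamma\in(0,\frac14)$ such that $\mathcal T=e^\gamma\mathcal T_0$ has no spectrum on the unit circle. Then $\mathcal H=\mathcal H_u\oplus\mathcal H_s$ with $\dim\mathcal H_u<\infty$. In an equivalent norm, $\mathcal T|_{\mathcal H_s}$ and $(\mathcal T|_{\mathcal H_u})^{-1}$ are strict contractions. Let $P_u,P_s$ be the projections. By density there is a linear map $\xi\mapsto v(\xi)$, from $\mathcal H_u$ to smooth compactly supported fields in $\mathcal H$, with $P_uv(\xi)=\xi$. We use $v=v(\xi)$, $\|\xi\|\le1$, in \eqref{data}.

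\subsection{Choice of the initial data}
We use a finite-dimensional shooting argument, as in \cite{MZ}. Let $w$ be $\chi\star(B-B^\sharp)$ in the variables $(y,s)$, and put
\[
s_n=-\log\tau_0+n,\qquad x_n=\delta^{-1}e^{\gamma n}w(s_n).
\]
Then $x_0=v(\xi)+O(\tau_0/\delta)$. Fix $C_1\ge1$ so that $x_0$ lies in the box $\mathcal B=\{\|P_ux\|\le2,\ \|P_sx\|\le C_1\}$. We choose $\theta\le\theta_0$ small, then $\delta$ small, and then $\tau_0$ small with $\tau_0^{1/4}\le\theta\delta$.

Suppose that $|B-B^\sharp|\le\theta$. Then $w$ solves \eqref{linz}, with $B$ in place of $\BB$ in the term $\curl w\times\BB$, and with two forcing terms. The first comes from $u\times B$. It is $O(e^{-s/4})$, because $\|\sqrt\tau\,u(\sqrt\tau\,\cdot)\|_{L^4}\le\tau^{1/4}$. The second comes from $\nabla\chi$. In the original variables it is bounded in $L^2_t(H^1)^*$, as in Lemma \ref{LHolder}. It is supported where $r\simeq e^{s/2}$, so the weight makes it $O(e^{-(N-1)s/2})$. The energy estimate gives
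\begin{equation}\label{step}
\sup_{[s_n,s_{n+1}]}\|w\|\lesssim\delta e^{-\gamma n}(1+\|x_n\|),\qquad x_{n+1}=\mathcal Tx_n+r_n,\qquad\|r_n\|\lesssim\theta(1+\|x_n\|).
\end{equation}

We claim that if $x_0,\dots,x_n\in\mathcal B$, then the solution exists up to $s_{n+1}$, with $|B-B^\sharp|\le\theta/2$. By continuity and Lemma \ref{LHolder}, we may assume $|B-B^\sharp|\le\theta$ up to the time considered. Given $(x,t)$, put $t'=\max(t_0,t-c_1^2\varrho^2)$. If $c_1=c_1(\theta)$ is small, Lemma \ref{LHolder} shows that $B-B^\sharp$ changes by at most $\theta/4$ between $(x,t)$ and $(x,t')$. If $t'=t_0$, its value at $(x,t')$ is $O(\delta)$. Otherwise $|x|/\sqrt{-t'}\le1/c_1$. In that region $w$ is uniformly H\"older continuous and is $O(\delta)$ in $L^2$, so $|w|\le\theta/4$ for small $\delta$. This proves the claim.

Let $\Xi_n$ be the set of $\xi$ for which $x_0,\dots,x_n\in\mathcal B$. These sets are compact and decreasing, and $r_n$ is continuous and $O(\theta)$ on $\Xi_n$. Extend each $r_n$ continuously to the unit ball of $\mathcal H_u$, with the same bound. By Brouwer's theorem, for each $n$ there is $\xi$ with
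\[
P_ux_0(\xi)=-\sum_{i<n}(\mathcal T|_{\mathcal H_u})^{-i-1}P_ur_i(\xi).
\]
For small $\theta$, the solution of the recursion in \eqref{step} with this initial value stays in $\mathcal B$ for $n$ steps. By induction it coincides with the true sequence. So $\Xi_n\ne\emptyset$, and we can take $\xi\in\bigcap_n\Xi_n$.

The corresponding solution exists on $[t_0,0)$, with $|B|\le\Lambda$, $\|u\|_{L^4}\le1$ and $\|w(s)\|\lesssim e^{-\gamma s}$. By Lemma \ref{LHolder}, $B(\sqrt\tau\,y,t)\to\BB(y)$ locally uniformly. Hence $\sqrt\tau J(\sqrt\tau\,y,t)\to\curl\BB\not\equiv0$ in the sense of distributions. Shifting time by $T=\tau_0$ completes the proof of Theorem \ref{T1}.\qed

\end{document}
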